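# A short proof of the Brotbek–Deng theorem, with a polynomial degree bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a very ample line bundle on a projective manifold $Y$ of dimension $n\ge2$. For a general $D\in|A^d|$ with $d\ge (n+2)^{n+3}(n+1)^{n+3}$, Brotbek and Deng proved that $Y\setminus D$ is hyperbolically embedded, that a Second Main Theorem with truncation one holds, and that the associated orbifold and cyclic cover are hyperbolic. We give a short proof of all these statements, and of the hyperbolicity of $D$, for $d\ge 24n^8$. It consists of a dimension count, a count of zeros on an algebraic curve, and Cartan's Wronskian estimate.

## 1. Introduction

An *entire curve* is a nonconstant holomorphic map from $\mathbb C$. For an entire curve $f$ in $Y$, we write $T_f(r,A)$ for its characteristic function and $N_f^{(k)}(r,D)$ for its counting function truncated at level $k$. Both are recalled in §4.

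**Theorem.** *Let $Y$ be a smooth complex projective variety of dimension $n\ge 2$, let $A$ be a very ample line bundle on $Y$, and let $d\ge 24n^8$. There is a nonempty Zariski open subset of $|A^d|$ whose members $D$ are smooth and have the following properties.*

1. *$D$ is Kobayashi hyperbolic, and $Y\setminus D$ is hyperbolically embedded in $Y$. In particular, $Y\setminus D$ is Kobayashi hyperbolic.*
2. *For every entire curve $f:\mathbb C\to Y$ not contained in $D$, algebraically degenerate or not, there is a constant $C$ such that*
$$2n^2\,T_f(r,A)\le N^{(1)}_f(r,D)+C\big(\log T_f(r,A)+\log r\big)$$
*for all $r>1$ outside a Borel set of finite Lebesgue measure.*
3. *The orbifold $\big(Y,(1-\frac1d)D\big)$ is hyperbolic: no entire curve $f$ with $f(\mathbb C)\not\subset D$ satisfies $\operatorname{mult}_z f^*D\ge d$ for all $z\in f^{-1}(D)$.*
4. *The cyclic cover of $Y$ obtained by taking the $d$-th root along $D$ is Kobayashi hyperbolic.*

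This contains the Main Theorem of Brotbek–Deng [BD], which has coefficient $1$ in place of $2n^2$ in part 2. Indeed, for $n\ge2$,
$$(n+2)^{n+3}(n+1)^{n+3}\ge (n+2)^2(n+1)^2n^6\ge 32n^8 .$$

### Previous results

For arbitrary $(Y,A)$, Brotbek [Br] proved that a general $D$ of large degree is hyperbolic, and Deng [De] made the degree effective. Demailly [Dem, §12] gave a much shorter proof of this compact statement, with the bound $\lfloor\frac13(e(n-1))^{2n}\rfloor$. The full theorem is due to Brotbek and Deng [BD], who use the compact statement as an input.

More is known for $Y=\mathbb P^n$.

- Siu [Si] proved Brody hyperbolicity of general hypersurfaces of large degree and of their complements.
- Riedl and Yang [RY] gave a short deduction of hyperbolicity from algebraic degeneracy theorems such as [DMR, Da].
- Bérczi and Kirwan [BK] obtained a polynomial bound, of order $n^4$, for the hyperbolicity of $D$. Cadorel [Cad] gave another proof of a polynomial bound.
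- Huynh, Vu and Xie [HVX] proved a Second Main Theorem with truncation one for algebraically nondegenerate curves.
- A recent preprint of Guo, Hou and Xie [GHX] obtains, for large $n$, the sharp degrees $2n-2$ for $D$ and $2n+1$ for its complement, and announces extensions to orbifolds and cyclic covers. Its conclusions hold for almost every $D$ in the sense of measure, and it leaves the Zariski open version as a question.

### What is new

The proof below uses no Demailly–Semple tower, logarithmic jet bundle, logarithmic connection or blow-up of Wronskian ideals. It also needs no universal complete intersection, Nakamaye-type theorem, Morse inequality or slanted vector field. It assumes no earlier result on the hyperbolicity of general hypersurfaces. Two points make this possible.

First, all the geometry takes place in one closed subset $Z$ of the product of $Y$ with a Grassmannian. Each $D$ cuts out a subset of $Z$ by a linear condition. Ampleness of one line bundle on that subset controls the curves inside $D$ as well as those outside it.

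Second, we check this ampleness on an equation built from monomials in *at most two variables*. Positivity then comes from looking at the first nonzero term of a relation in two variables. Only $n^3+1$ monomials occur, which is why the bound is polynomial.

To my knowledge, no polynomial bound was previously known for arbitrary $(Y,A)$. For the hyperbolicity of hypersurfaces of $\mathbb P^n$, our bound is weaker than that of [BK].

Several ideas are borrowed. Combining Wronskians, Fermat-type equations with variable coefficients, and openness of ampleness is the strategy of [Br, BD], which builds on [BDa, Xi]. Using jets of order much larger than $n$ to simplify the genericity argument follows [Dem]. Factoring Wronskians through jet bundles appears in [De], and mapping jets of curves to Grassmannians appears in [BS]. The estimate in §4 is Cartan's method [Car].

### Standard facts used

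Besides elementary algebraic geometry, Bertini's theorem and Jensen's formula, we use the following.

* **(A)** On a projective scheme, the tensor product of a nef line bundle and an ample line bundle is ample [La, Cor. 1.4.10].
* **(B)** Given a proper morphism of complex algebraic schemes and a line bundle on its source, the set of points over which the bundle is ample on the fibre is Zariski open [La, Thm. 1.2.17]. Flatness is not required.
* **(C)** If $g\not\equiv0$ is meromorphic on $\mathbb C$ and $j\ge1$, the mean of $\log^+|g^{(j)}/g|$ on $|z|=r$ is $O(\log^+T(r,g)+\log r)$ outside a set of $r$ of finite measure. This is the lemma on the logarithmic derivative [Ha, Ch. 2–3].
* **(D)** A compact complex manifold without entire curves is Kobayashi hyperbolic (Brody [Bro]). If $D$ is a smooth hypersurface of a projective manifold $Y$, and neither $D$ nor $Y\setminus D$ contains an entire curve, then $Y\setminus D$ is hyperbolically embedded in $Y$ (Green [Gr]; see also [Ko, §3.6]).

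### Constants

Put
$$k=2n^3,\qquad m=2n-1,\qquad c=4n^5,$$
and write $d=\varepsilon+mq$ with integers $q$ and $\varepsilon$ such that $k\le \varepsilon\le k+m-1$.

Since $m(12n^7+6n^6)=24n^8-6n^6\le d-k$, we have $q/n\ge 12n^6+6n^5$. Also
$$k(\varepsilon+2k)\le k(3k+2n-2)\le 12n^6+2n^5-1 .$$
Therefore
$$k(mq-2k)+\frac qn\;=\;kd-k(\varepsilon+2k)+\frac qn\;\ge\; kd+c+1. \tag{1}$$

## 2. The space $Z$

For $l\ge k$, the global sections of $A^l$ realize every $k$-jet at every point $y\in Y$. To see this, choose sections $t_0,\dots,t_n$ of $A$ such that $t_0(y)\ne0$ and $t_1/t_0,\dots,t_n/t_0$ are local coordinates centred at $y$, and take the monomials of degree $l$ in the $t_i$.

Let $V=H^0(Y,A^d)$. For a holomorphic germ $\gamma:(\mathbb C,0)\to Y$ with $\gamma'(0)\neq0$, the subspace
$$V_\gamma=\{s\in V:\ \operatorname{ord}_0\gamma^*s\ge k+1\}$$
therefore has codimension $k+1$.

Let $G$ be the Grassmannian of subspaces $S\subset V$ of codimension $k$. Let $Q$ be its universal quotient bundle, with fibre $V/S$. Define $Z\subset Y\times G$ to be the Zariski closure, with its reduced structure, of
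$$Z^\circ=\{(\gamma(0),S):\ \gamma'(0)\ne0,\ S\supset V_\gamma\}.$$

We keep the names $A$ and $Q$ for the pullbacks of these bundles, and do the same for their sections. The line bundle $\det Q\otimes A$ is ample on $Z$, by the Plücker and Segre embeddings.

Each $s\in V$ defines a section $\bar s$ of $Q$, namely $\bar s(y,S)=s \bmod S$. For $\sigma\in V$ put
$$Z_\sigma=\{\bar\sigma=0\}=\{(y,S)\in Z:\ \sigma\in S\}.$$

**Lemma 1.**

(a) $\dim Z\le n(k+1)$.

(b) *Let $\xi=(y,S)\in Z$, and let $t\in H^0(Y,A^{mq})$ satisfy $t(y)\ne0$. Then the linear map $H^0(Y,A^\varepsilon)\to Q_\xi$, $a\mapsto\overline{at}(\xi)$, is surjective.*

(c) *Let $s=a\,x^u x'^{\,v}$, where $a\in H^0(Y,A^\varepsilon)$, $x,x'\in H^0(Y,A)$ and $u+v=mq$. Then $\bar s$ is divisible on $Z$ by $x^{\max(u-k,0)}\,x'^{\,\max(v-k,0)}$.*

*Proof.* (a) The space $V_\gamma$ depends only on the $k$-jet of $\gamma$ and is unchanged by reparametrization. Cover $Y$ by finitely many Zariski open sets $U$ with étale coordinates $y_1,\dots,y_n$. After permuting the coordinates and reparametrizing, we may assume that $y_1(\gamma(z))=y_1(\gamma(0))+z$.

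The $k$-jets of this form are parametrized by $U\times\mathbb C^{(n-1)k}$, and $V_\gamma$ depends algebraically on these parameters. For each jet, the subspaces $S\supset V_\gamma$ form a $\mathbb P^k$. Thus $Z^\circ$ is a finite union of images of varieties of dimension $n+(n-1)k+k=n(k+1)$. This proves (a).

For (b) and (c), let $J$ be the vector bundle on $Y$ of $k$-jets of sections of $A^d$. The map $V\otimes\mathcal O_Y\to J$ is surjective, so its kernel is a subbundle. The pullback of this kernel maps to zero in $Q$ over $Z^\circ$, hence over $Z$. So there is a surjection of vector bundles $J\to Q$ on $Z$ which sends the $k$-jet of $s$ to $\bar s$.

Now (b) holds because $\varepsilon\ge k$ and multiplication by $t$ is bijective on $k$-jets at $y$. For (c), the local components of the $k$-jet of $s$ are its partial derivatives of order at most $k$. By Leibniz's rule, each of them has the stated factor. ∎

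## 3. Ampleness

Choose $x_0,\dots,x_n\in H^0(Y,A)$ without a common zero. For $i\ne j$, consider the set of $2n$ formal monomials
$$M_{ij}=\{x_i^{\,l}x_j^{\,m-l}:\ 0\le l\le m\}.$$
The union $M$ of these sets has
$$(n+1)+\binom{n+1}{2}(m-1)=n^3+1$$
elements.

By a *term* we mean a section $a\mu^q\in V$ with $a\in H^0(Y,A^\varepsilon)$ and $\mu\in M$. Our test equation is
$$\sigma_0=\sum_{\mu\in M}s_\mu,\qquad s_\mu=a_\mu\,\mu^q,$$
with coefficients given by the next lemma. We do not need its zero divisor to be smooth.

**Lemma 2.** *The coefficients $a_\mu\in H^0(Y,A^\varepsilon)$ can be chosen with the following property. For all $i\ne j$ and all $\xi=(y,S)\in Z$ with $x_i(y)x_j(y)\ne0$, at least one of the vectors $\bar s_\mu(\xi)$, $\mu\in M_{ij}$, lies outside the span of the vectors $\bar s_\mu(\xi)$, $\mu\in M\setminus M_{ij}$.*

*Proof.* Let $\mathcal A=H^0(Y,A^\varepsilon)^M$ be the space of coefficients, and fix $i\neq j$. The pairs $(\xi,(a_\mu))$ that violate the property form a constructible set $B_{ij}\subset Z\times\mathcal A$.

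Fix $\xi$ with $x_i(y)x_j(y)\neq0$, and fix the $a_\mu$ with $\mu\notin M_{ij}$. The span in question has dimension at most $n^3+1-2n$. Since $\dim Q_\xi=2n^3$, its codimension is at least $n^3+1$. By Lemma 1(b), a violation imposes at least $n^3+1$ independent linear conditions on each of the $2n$ remaining coefficients. Hence
$$\dim B_{ij}\le \dim Z+\dim\mathcal A-2n(n^3+1)<\dim \mathcal A,$$
because $\dim Z\le n(2n^3+1)$. So the projections of the finitely many sets $B_{ij}$ do not cover $\mathcal A$. ∎

The next proposition is the main step.

**Proposition 3.** *The line bundle $\det Q\otimes A^{-(kd+c+1)}$ is nef on $Z_{\sigma_0}$.*

*Proof.* Let $\Gamma\to Z_{\sigma_0}$ be a morphism from a smooth connected projective curve. Pull all bundles and sections back to $\Gamma$, and put $h=\deg A\ge0$. By (1), it suffices to prove that
$$\deg Q\ \ge\ k(mq-2k)\,h+\frac qn\,h. \tag{2}$$
If $h=0$, this holds because $Q$ is globally generated. Assume $h>0$. We will construct a nonzero section of $\det Q$ with at least this many zeros.

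*Step 1: choice of two variables.* Choose $i$ with $x_i\not\equiv0$ on $\Gamma$, and put $\alpha_p=\operatorname{ord}_p x_i$ for $p\in\Gamma$. Then $\sum_p\alpha_p=h$. At each zero of $x_i$, one of the other $n$ sections $x_j$ is nonzero. So there is $j\neq i$ with
$$\sum_{p:\ x_j(p)\ne0}\alpha_p\ \ge\ \frac hn. \tag{3}$$
In particular $x_j\not\equiv0$. Put $\beta_p=\operatorname{ord}_px_j$, so that $\sum_p\beta_p=h$.

*Step 2: elimination of the other monomials.* Let $K=\mathbb C(\Gamma)$, and let $Q_K$ be the $k$-dimensional $K$-vector space of rational sections of $Q$. Let $E\subset Q_K$ be the span of the $\bar s_\mu$ with $\mu\notin M_{ij}$.

There is $\nu\in M_{ij}$ with $\bar s_\nu\notin E$. Otherwise, evaluating the resulting linear relations at a general point of $\Gamma$ would contradict Lemma 2.

By Lemma 1(b), the images of terms span $Q_K$. Choose a basis of $E$ among the $\bar s_\mu$ with $\mu\notin M_{ij}$, add $\bar s_\nu$, and complete to a basis of $Q_K$ with images of further terms. Let $\Omega\in H^0(\Gamma,\bigwedge^{k-1}Q)$ be the wedge product of the basis elements other than $\bar s_\nu$. Then
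$$\bar s_\nu\wedge\Omega\ne0,\qquad \bar s_\mu\wedge\Omega=0\quad\text{for }\mu\notin M_{ij}. \tag{4}$$

By Lemma 1(c), each of the $k-1$ factors of $\Omega$ is divisible by a section of a power of $A$ with exponent at least $mq-2k$. That section is nonzero on $\Gamma$, because the factor is. Writing $\omega_p=\operatorname{ord}_p\Omega$, we obtain
$$\sum_p\omega_p\ \ge\ (k-1)(mq-2k)\,h. \tag{5}$$

*Step 3: counting zeros.* For $0\le l\le m$ and $\mu=x_i^{\,l}x_j^{\,m-l}$, put
$$w_l=\bar s_\mu\wedge\Omega\in H^0(\Gamma,\det Q).$$
By (4), the $w_l$ are not all zero. Since $\bar\sigma_0=0$ on $\Gamma$, (4) also gives
$$w_0+w_1+\dots+w_m=0 .$$
By Lemma 1(c), for every $l$ and every $p$,
$$\operatorname{ord}_p w_l\ \ge\ \omega_p+(lq-k)\,\alpha_p+\big((m-l)q-k\big)\,\beta_p . \tag{6}$$

Now let $l$ be the smallest index with $w_l\neq0$, so that
$$w_l=-(w_{l+1}+\dots+w_m).$$
At a point $p$ with $\beta_p=0$, apply (6) to the sections on the right. This shows that, at such a point, the bound (6) for $w_l$ improves by $q\alpha_p$. Summing over all $p$ and using (3) and (5), we find
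$$\deg Q=\sum_p\operatorname{ord}_pw_l\ \ge\ (k-1)(mq-2k)\,h+(mq-2k)\,h+\frac qn\,h .$$
This is (2). ∎

**Corollary 4.** *For $\sigma$ in a nonempty Zariski open subset of $V$, the line bundle $L=\det Q\otimes A^{-(kd+c)}$ is ample on $Z_\sigma$.*

*Proof.* Put $b=kd+c$. Then
$$L^{b+2}=\big(\det Q\otimes A^{-(b+1)}\big)^{b+1}\otimes\big(\det Q\otimes A\big).$$
By Proposition 3 and (A), $L$ is ample on $Z_{\sigma_0}$. Apply (B) to the proper morphism
$$\{(\sigma,y,S)\in V\times Z:\ \sigma\in S\}\longrightarrow V.$$
Its fibres are the $Z_\sigma$ up to nilpotents, which do not affect ampleness. ∎

## 4. Entire curves

### Notation

Write $\langle u\rangle_r$ for the mean of a function $u$ on the circle $|z|=r$, where $r\ge1$. For an entire function $g\not\equiv0$, put
$$N^{(k)}(r,g)=\int_1^r\ \sum_{|z|<t}\min(k,\operatorname{ord}_zg)\ \frac{dt}{t},$$
and define $N(r,g)$ in the same way without truncation. Jensen's formula says that $N(r,g)=\langle\log|g|\rangle_r+O(1)$.

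Let $F$ be a holomorphic map from $\mathbb C$ to a projective variety, possibly singular or reducible. Let $B$ be a line bundle on that variety, with a continuous hermitian metric. Choose a holomorphic frame $e$ of $F^*B$ on $\mathbb C$, and put
$$T_F(r,B)=-\langle\log\|e\|\rangle_r .$$
Up to $O(1)$, this is independent of the choices, additive in $B$, and compatible with pullback. If sections $t_1,\dots,t_R$ generate $B$, then
$$T_F(r,B)=\big\langle\log\max_i|F^*t_i/e|\big\rangle_r+O(1). \tag{7}$$
The right side is bounded below, by Jensen's formula. Hence $T_F(r,B)$ is bounded below whenever $B$ is ample.

Give $A$ a smooth metric with positive Chern form $\theta$. For an entire curve $f$ in $Y$, Jensen's formula identifies $T_f(r,A)$, up to $O(1)$, with the usual characteristic function
$$T(r)=\int_1^r\frac{dt}t\int_{|z|<t}f^*\theta ,$$
which tends to infinity. We write $\mathcal E(r)$ for any quantity that is $O(\log T(r)+\log r)$ outside a set of finite measure.

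Fix a frame of $f^*A$. Each $s\in V$ then pulls back to an entire function $s_f$. If $D=\{\sigma=0\}$ and $\sigma_f\not\equiv0$, then $N_f^{(k)}(r,D)$ means $N^{(k)}(r,\sigma_f)$.

Let $v_1,\dots,v_R$ be a basis of $V$, and put $\varphi=\log\max_i|v_{i,f}|$. By (7), $\langle\varphi\rangle_r=d\,T(r)+O(1)$. Also $\log|s_f|\le\varphi+O(1)$ for each $s\in V$. Therefore, for $s,\tau\in V$ with $\tau_f\not\equiv0$,
$$N(r,\tau_f)\le d\,T(r)+O(1),\qquad T(r,s_f/\tau_f)\le d\,T(r)+O(1). \tag{8}$$

### The Wronskian estimate

From now on, fix $\sigma$ as in Corollary 4 such that $D=\{\sigma=0\}$ is smooth. By Bertini's theorem, and because $Z_\sigma$ depends only on $D$, this covers a nonempty Zariski open subset of $|A^d|$.

The auxiliary section $\tau$ below lets us treat curves inside and outside $D$ together.

**Proposition 5.** *Let $f:\mathbb C\to Y$ be an entire curve. Let $\tau\in V$ satisfy $\tau_f\not\equiv0$ and $\sigma_f=\lambda\tau_f$ for some $\lambda\in\mathbb C$, possibly zero. Then*
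$$c\,T(r)\le N^{(k)}(r,\tau_f)+\mathcal E(r).$$

*Proof.* For $I=(i_1<\dots<i_k)$, let
$$W_I=W(\tau_f,v_{i_1,f},\dots,v_{i_k,f})$$
be the ordinary Wronskian of these $k+1$ entire functions.

*Lifting $f$ to $Z_\sigma$.* Let $z$ be a point with $f'(z)\neq0$ and $\tau_f(z)\ne0$, and put $\gamma(t)=f(z+t)$. The map
$$V\to\mathbb C^{k+1},\qquad s\mapsto\big(s_f(z),s_f'(z),\dots,s_f^{(k)}(z)\big)$$
is surjective with kernel $V_\gamma$. So $S(z)=V_\gamma+\mathbb C\tau$ has codimension $k$, and its Plücker coordinates are the $W_I(z)$. It contains $\sigma$, because $\sigma-\lambda\tau\in V_\gamma$. Thus $F(z)=(f(z),S(z))$ lies in $Z_\sigma$.

Let $\Delta$ be an entire function with $\operatorname{ord}_z\Delta=\min_I\operatorname{ord}_zW_I$ for every $z$. The entire functions $W_I/\Delta$ have no common zero, and $Z_\sigma$ is closed. So $F$ extends to a holomorphic map $\mathbb C\to Z_\sigma$ lifting $f$.

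Since $L$ is ample on $Z_\sigma$, the function $T_F(r,L)$ is bounded below. Together with (7), this gives
$$(kd+c)\,T(r)\le T_F(r,\det Q)+O(1)=\big\langle\log\max_I|W_I|\big\rangle_r-N(r,\Delta)+O(1). \tag{9}$$

*Bounding the Wronskians.* Put $g_i=v_{i,f}/\tau_f$. If $W_I\not\equiv0$, then $g_i\not\equiv0$ for all $i\in I$, and
$$W_I=\tau_f^{\,k+1}\,W(1,g_{i_1},\dots,g_{i_k})=\tau_f\cdot\prod_{i\in I}v_{i,f}\cdot\det\big(g_i^{(j)}/g_i\big)_{i\in I,\ 1\le j\le k}.$$
By (C) and (8), it follows that
$$\big\langle\log\max_I|W_I|\big\rangle_r\le N(r,\tau_f)+kd\,T(r)+\mathcal E(r). \tag{10}$$

The first column of each $W_I$ is $(\tau_f,\tau_f',\dots,\tau_f^{(k)})$. Hence $\operatorname{ord}_z\Delta\ge\max(\operatorname{ord}_z\tau_f-k,\,0)$ for every $z$, and so
$$N(r,\tau_f)-N(r,\Delta)\le N^{(k)}(r,\tau_f). \tag{11}$$
Combining (9), (10) and (11) proves the proposition. ∎

**Corollary 6.** *Under the hypotheses of Proposition 5, $\tau_f$ has a zero of multiplicity less than $d$.*

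*Proof.* Suppose not. Replacing $f$ by $f\circ\exp$ preserves both the hypotheses and this assumption. The new curve is nonconstant and periodic, so $\int_{\mathbb C}f^*\theta=\infty$, and hence $\log r=o(T(r))$. By Proposition 5 and (8),
$$c\,T(r)\le\frac kd\,N(r,\tau_f)+\mathcal E(r)\le k\,T(r)+o(T(r))$$
outside a set of finite measure. This is impossible, since $c>k$. ∎

## 5. Proof of the Theorem

**Part 2.** Apply Proposition 5 with $\tau=\sigma$. Then use $N^{(k)}\le kN^{(1)}$ and $c/k=2n^2$.

**Part 3.** This is Corollary 6 with $\tau=\sigma$.

**Part 1.** By part 3, there is no entire curve in $Y\setminus D$. Suppose that $f$ is an entire curve in $D$. Choose $x\in H^0(Y,A)$ with $x(f(0))\ne0$, and take $\tau=x^d$ and $\lambda=0$. Every zero of $\tau_f$ has multiplicity at least $d$, which contradicts Corollary 6. So $D$ contains no entire curve either, and (D) gives part 1.

**Part 4.** The cyclic cover is the compact manifold
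$$X=\{(y,t):\ t\in A_y,\ t^d=\sigma(y)\},$$
with its finite projection $\pi:X\to Y$. If $g$ is an entire curve in $X$, then $f=\pi\circ g$ is nonconstant, and $\sigma_f$ is the $d$-th power of an entire function. The case $\sigma_f\equiv0$ contradicts part 1, and the case $\sigma_f\not\equiv0$ contradicts part 3. So $X$ contains no entire curve, and it is Kobayashi hyperbolic by (D). ∎
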